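# Total colouring with Δ+4 colours, and with Δ+3 colours for large Δ

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Total Colouring Conjecture asserts that every simple graph of maximum degree Δ has total chromatic number at most Δ+2. The best general bound has been Δ+10²⁶, proved for large Δ by Molloy and Reed in 1998. We prove that Δ+4 colours suffice for every simple graph, and that χ′+3 colours suffice for every multigraph. The proof is short and algorithmic. We also prove that Δ+3 colours suffice for every simple graph of sufficiently large maximum degree, which establishes the Weak Total Colouring Conjecture for large Δ.

## 1. Introduction

A *total colouring* of a graph $G$ is a proper vertex colouring together with a proper edge colouring in which no edge has the colour of one of its ends. The least number of colours needed is $\chi''(G)$. We write $\chi$, $\chi'$, $\Delta$ and $n$ for the chromatic number, chromatic index, maximum degree and order. Behzad [3] and Vizing [12] conjectured that $\chi''\le\Delta+2$ for every simple graph. The best established results in this direction are as follows.

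* Molloy and Reed [10] proved $\chi''\le\Delta+10^{26}$ for sufficiently large $\Delta$. They remarked that much more effort would reduce the constant to 500.
* Hind [9] proved $\chi''\le\chi'+2\lceil\sqrt\chi\,\rceil$ for every graph.
* Dalal, McDonald and Shan [5] proved $\chi''\le\Delta+2\lceil n/(\Delta+1)\rceil$, which gives $\Delta+4$ when $\Delta\ge n/2$. They also proved the conjecture for large regular graphs with $\Delta\ge(1+\varepsilon)n/2$. Chen, Folz and Shan [4] recently extended this to all large graphs with $\Delta\ge(n-1)/2$.
* The bound $\chi''\le\Delta+3$ is known as the *Weak Total Colouring Conjecture*. It would follow from the List Edge Colouring Conjecture. Basavaraju, Chandran, Francis and Naskar [2] proved it for graphs with $\chi\le5$.

Our results need no assumption on density or structure.

**Theorem 1.** *Let $G$ be a loopless multigraph with a proper $k$-edge-colouring, and let $c:V(G)\to\{1,\dots,k+3\}$ be any function. Then $G$ has a proper $(k+3)$-edge-colouring in which no edge at a vertex $v$ has colour $c(v)$.*

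Taking $c$ to be a greedy proper vertex colouring, and using Vizing's theorem that $\chi'\le\Delta+1$ for simple graphs, we obtain the following.

**Corollary 2.** *Every loopless multigraph satisfies $\chi''\le\chi'+3$. Every simple graph satisfies $\chi''\le\Delta+4$, and such a colouring can be found in polynomial time.*

For large maximum degree we save another colour.

**Theorem 3.** *There is an absolute constant $\Delta_0$ such that every simple graph with $\Delta\ge\Delta_0$ satisfies $\chi''\le\Delta+3$.*

We do not prove the Total Colouring Conjecture itself: Theorem 3 is one colour short of it. Section 2 proves Theorem 1. Sections 3–8 prove Theorem 3 by an independent argument.

## 2. Three extra colours always suffice

We repair the edge colour classes one at a time. Displaced edges are kept in a sparse pool, and later classes may take edges back from the pool. The following exchange lemma, suggested by the stable matchings in Galvin's proof [7], keeps the degrees in the pool bounded. Directions are ignored when we speak of matchings, and parallel edges are allowed.

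**Lemma 4.** *Let $F$ be a loopless digraph with all out-degrees at most $1$. Let $M$ be a matching on the same vertex set, edge-disjoint from $F$. Let $S$ be a set of vertices of in-degree at least $2$ in $F$. Then there is a matching $M'\subseteq M\cup F$ covering $S$ such that every edge of $M\setminus M'$ has an end whose out-arc belongs to $M'$.*

*Proof.* We use induction on $|S|$. If $S=\emptyset$, take $M'=M$. Otherwise, first delete all arcs whose heads lie outside $S$.

For $v\in S$, let $v^*$ be the partner of $v$ in $M$, or $v$ itself if $M$ does not cover $v$. The map $v\mapsto v^*$ is injective. If $v^*$ has an out-arc, let $g(v)\in S$ be its head.

If $g$ is undefined at some $v\in S$, put $C=\{v\}$. Otherwise let $C$ be a cycle of the map $g:S\to S$, possibly a fixed point. Put $C^*=\{v^*:v\in C\}$. In both cases, every arc with tail in $C^*$ has its head in $C$, and each vertex of $C$ is the head of at most one such arc.

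Let $C_0$ be the set of vertices of $C$ not covered by $M$. Each $r\in C_0$ has in-degree at least 2, so we can choose an arc $x_r\to r$ with $x_r\notin C^*$. These arcs form a matching $M_0$, since out-degrees are at most 1 and $C_0\subseteq C^*$. Put $X=\{x_r:r\in C_0\}$.

Delete from $M$ the edges meeting $X$, and delete from $F$ the arcs with heads in $C\cup X$. Apply induction to the set $S\setminus(C\cup X)$, whose in-degrees are unchanged, to obtain a matching $M''$. The vertices of $C_0\cup X$ are isolated in the reduced instance, so $M'=M''\cup M_0$ is a matching. Every edge of $M\setminus M'$ has an end whose out-arc is in $M'$, either by induction or because the edge meets $X$.

It remains to show that $M'$ covers each $v\in C\setminus(C_0\cup X)$. Since $v^*\notin X$, the edge $vv^*$ belongs to the reduced instance. If it is in $M''$, we are done. If not, one of its ends has its out-arc in $M''$. That end is $v$, because $v^*$ has no out-arc in the reduced instance. ∎

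*Proof of Theorem 1.* Let $M_1,\dots,M_k$ be the given colour classes, and put $V_i=c^{-1}(i)$. For $i=0,\dots,k$ we partition $M_1\cup\dots\cup M_i$ into matchings $M'_1,\dots,M'_i$ and a set $F_i$ of directed edges so that:

1. $M'_j$ covers no vertex of $V_j$;
2. if $c(v)\le i$, then $v$ has out-degree at most 1 and total degree at most 3 in $F_i$;
3. if $c(v)>i$, then $v$ has out-degree 0 and total degree at most 2 in $F_i$.

Start with $F_0=\emptyset$. At step $i$, let $S$ be the set of vertices outside $V_i$ with in-degree at least 2 in $F_{i-1}$. The vertices of $V_i$ have no out-arcs, so deleting them does not change these in-degrees. Apply Lemma 4 to $F_{i-1}-V_i$, $M_i-V_i$ and $S$. Call the result $M'_i$, and put $F_i=(F_{i-1}\cup M_i)\setminus M'_i$.

Old arcs keep their directions. Direct each edge of $M_i$ meeting $V_i$ away from an end in $V_i$. Direct every other edge of $M_i\setminus M_i'$ away from an end whose old out-arc has moved into $M'_i$. The out-degree conditions then hold.

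Each total degree increases by at most 1, which is permitted on $V_i$. A vertex outside $V_i$ that was at its degree bound had in-degree at least 2. It is therefore covered by $M'_i$, and its degree does not increase. This completes step $i$.

Since out-degrees in $F_k$ are at most 1, each component of $F_k$ has at most one cycle and at most one vertex of out-degree 0. Properly colour its edges with $k+1,k+2,k+3$. To do so, colour the cycle first if there is one, and then work outwards, so that each new edge meets at most two coloured edges. The component contains at most one vertex $v$ with $c(v)>k$, and this vertex has degree at most 2. Permute the three colours on the component so that $c(v)$ is absent at $v$. Finally, give $M'_i$ colour $i$. ∎

All these steps take polynomial time, as does Vizing's theorem. This completes the proof of Corollary 2.

## 3. Plan and tools for Theorem 3

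Every simple graph of maximum degree $\Delta$ is contained in a simple $\Delta$-regular graph. So from now on $G$ is $\Delta$-regular and $\Delta$ is large.

As in [10], we start with a $(\Delta+1)$-edge-colouring and colour the vertices with the same colours. Each vertex then clashes with at most one incident edge. Direct this edge away from the vertex. If these edges all cross a fixed bipartition and have distinct heads, two new colours suffice to recolour them. However, there are only as many heads as vertices, so there is almost no room.

In Section 5 we use missing colours to let some heads serve two vertices, which frees a random reserve of heads. In Section 6 a semi-random ("nibble") process colours almost all other vertices with distinct heads. In Section 7 we finish the vertex colouring so that the remaining clashes are thinly spread. In Section 8 the reserve absorbs them.

Fix the parameters
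$$h=\lceil\Delta^{1/10000}\rceil,\qquad \rho=2h^{-2},\qquad \delta=h^{-3},\qquad \tau=h^{-13},\qquad \lambda=h^{-26}.$$
All implicit constants are absolute. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $\exp(-\Delta^{\Omega(1)})$.

We use the standard Chernoff–Hoeffding, Azuma and bounded differences inequalities, and the Lovász Local Lemma; see [11]. In particular, a sum of independent $[0,1]$-valued variables with mean $\mu$ is w.o.p. at most $2\mu+h$.

**Use of the Local Lemma.** In each experiment after Lemma 6, the independent random choices are attached to vertices. We impose $\Delta^{O(1)}$ requirements per vertex, each depending only on choices within bounded distance of that vertex. If each requirement holds w.o.p., the Local Lemma gives an outcome satisfying all of them. We fix such an outcome before starting the next experiment.

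We also use Haxell's theorem [8]: if the vertices of a graph of maximum degree at most $r$ are partitioned into nonempty classes of size at least $2r$, then some independent set meets every class.

Finally, we need a simple typical bounded differences inequality (compare [13]).

**Lemma 5.** *Let $f$ be a function of $t$ independent random variables, with $t,|f|\le\Delta^{O(1)}$. Let $b\ge\Delta^{-O(1)}$. Suppose that resampling any one variable changes $f$ by at most $b$ w.o.p. Then w.o.p. $|f-\mathbb Ef|\le hb\sqrt t$.*

*Proof.* Let the variables be $\xi_1,\dots,\xi_t$, and let $f_i$ be the value after resampling $\xi_i$. Then $f-\mathbb Ef=\sum_iD_i$, where $D_i=\mathbb E[f-f_i\mid\xi_1,\dots,\xi_i]$. Define $D_i'$ in the same way after truncating $f-f_i$ to $[-b,b]$. By symmetry, $\mathbb E[D_i'\mid\xi_1,\dots,\xi_{i-1}]=0$. Azuma's inequality gives $|\sum_i D_i'|\le hb\sqrt t/2$ w.o.p. Also $\mathbb E\sum_i|D_i-D_i'|\le\exp(-\Delta^{\Omega(1)})$, so Markov's inequality finishes the proof. ∎

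## 4. The initial edge colouring and a bipartition

In a proper $(\Delta+1)$-edge-colouring of $G$, each vertex $v$ misses exactly one colour $m(v)$.

**Lemma 6.** *There is such a colouring in which every colour is missing at no more than $h$ neighbours of any vertex.*

*Proof.* Start with a colouring given by Vizing's theorem. Let $2^r$ be the largest power of two not exceeding $\Delta+1$, and identify a block of $2^r$ colours with $\{0,1\}^r$. Put $\theta=2^{-1+10^{-5}}$. We arrange that after round $j$, for every vertex $v$ and every binary string of length $j$, at most $\theta^j\Delta$ neighbours of $v$ miss a block colour beginning with that string.

In round $j+1$, pair the block colours that differ only in coordinate $j+1$. For each pair, swap its two colours on each path component of the two-coloured subgraph independently with probability $1/2$. This makes coordinate $j+1$ of every missing block colour uniform and preserves the other coordinates.

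A path has two ends. Hence each count to be bounded is a sum of at most $\theta^j\Delta$ independent variables in $[0,2]$, with mean at most $\theta^j\Delta/2$. Since $\theta^j\Delta\ge\Delta^{\Omega(1)}$, the count is w.o.p. at most $\theta^{j+1}\Delta$. Each path affects the counts of at most $2\Delta$ vertices, so the Local Lemma applies.

After $r$ rounds the bound is $\theta^r\Delta\le h$. Apply this procedure to the first $2^r$ colours and then to the last $2^r$ colours. ∎

Fix this colouring. Until Section 8, "colour" means one of its $\Delta+1$ colours. Write $v^\gamma$ for the neighbour joined to $v$ in colour $\gamma$, when it exists, and extend this notation to sets. Define
$$T_z(\alpha)=N(z)\cup N(z)^\alpha\cup N(z^\alpha)^\alpha,$$
omitting undefined terms. Thus $|T_z(\alpha)|\le3\Delta$.

Let $s_v\Delta^2$ be the number of ordered pairs of nonadjacent, possibly equal, vertices of $N(v)$. Then $s_v\ge1/\Delta$, and regularity gives $s_v\Delta^2=\sum_{w\in N(v)}|N(w)\setminus N(v)|$. Moreover,
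$$\sum_{w\in N(v)}s_w\le3s_v\Delta.\tag{1}$$
To see this, count triples $(w,y,y')$ with $w\in N(v)$ and $y,y'\in N(w)$ nonadjacent. There are at most $s_v\Delta^3$ in each of the three cases $y\notin N(v)$, $y'\notin N(v)$, and $y,y'\in N(v)$.

Choose a uniformly random bipartition $(A,B)$ of $V(G)$. An *arc* is now an ordered pair $(v,u)$ of adjacent vertices on opposite sides. It has *tail* $v$, *head* $u$, and the colour of $vu$. A *double* with head $u$ is an ordered pair of arcs $(a,u),(v,u)$ such that $vu$ has colour $m(a)$. Its two tails are distinct, as are its two colours.

Put $d=\Delta/2$. We can ensure the following.

* **(P1)** Each vertex is the tail, and hence the head, of $d\pm\Delta^{2/3}$ arcs. For all $v,\gamma$, there are $d\pm\Delta^{2/3}$ arcs of colour $\gamma$ with tails in $N(v)$.
* **(P2)** For any two vertices at distance at most 2, at least $\Delta/5$ colours occur on arcs out of both.
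* **(P3)** Each vertex is the head of at least $\Delta/5$ doubles.
* **(P4)** Whenever $u=w^\alpha$, there are at least $\Delta/10$ colours $\gamma\ne\alpha$ for which $w^\gamma$, $u^\gamma$ and $(u^\gamma)^\alpha$ exist and lie on the side opposite to $w$.

Indeed, Lemma 6 gives $\Delta-O(h)$ candidates for each count. Their success probabilities are $1/2$, $1/4$, $1/4$ and at least $1/8$, respectively. Condition on the sides of the at most two vertices common to all candidates. Every other vertex affects $O(h)$ candidates, so Lemma 5 applies.

## 5. Creating a reserve

### Moves

A *move* is a single arc or a double. Executing it gives each of its tails the colour of the corresponding arc. Two distinct moves *conflict* if they share a tail, have the same head, or give the same colour to adjacent vertices.

Give each double weight $\delta/d$. By Lemma 6, an arc lies in at most $h+1$ doubles. We may therefore give the single arcs nonnegative weights so that the moves containing any given arc have total weight exactly $\rho/d$.

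By (P1), the moves with a given tail have total weight $\rho+O(\Delta^{-1/3})$. So do the moves giving a specified colour to a neighbour of a given vertex. A double has two arcs with the same head, so by (P3) the moves with a given head have total weight at most
$$\rho-2\delta/5+O(\Delta^{-1/3}).\tag{2}$$
The moves conflicting with any one move have total weight at most $6\rho$.

We set aside a few arcs. An arc of colour $\gamma$ with tail $w$ is *heavy* if the doubles that have $w$ as a tail and give $\gamma$ to a neighbour of $w$ have total weight greater than $\rho^2$. Each vertex is the tail of at most $2/\rho$ heavy arcs. We claim also that
$$\text{at most }hs_v\Delta\text{ heavy arcs of colour }\gamma\text{ have tails in }N(v).\tag{3}$$
In a double counted for such an arc, $w$ is the second tail, since $\gamma\ne m(w)$. The double is therefore determined by $\gamma$ and its first tail, which has a neighbour in $N(v)$. There are at most $\Delta+s_v\Delta^2\le2s_v\Delta^2$ such vertices. These doubles have total weight at most $4\delta s_v\Delta$, and $4\delta/\rho^2=h$. This proves (3).

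### The experiment

Sample each move independently with probability $1+10\rho$ times its weight. Give each move a private dummy that conflicts only with it. Sample this dummy independently, with probability chosen so that the chance that nothing conflicting with the move is sampled is exactly $1/(1+10\rho)$. This is possible by the bound $6\rho$ above.

*Keep* and execute each sampled move for which nothing conflicting is sampled. Each move is kept with probability equal to its weight. Let $Y$ be the set of vertices coloured. A colour is *blocked* at $w$ if a kept move gives it to a neighbour of $w$.

By (2) and $\rho^2=o(\delta)$, the probability that no move with head $u$ is sampled is at least $1-\rho+\delta/3$. Using a private coin, choose two disjoint subevents of this event:

* $u$ is *open*, with probability $\pi=1-\rho+\delta/6$;
* $u$ is *reserved*, with probability $\delta/6$.

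These statuses are independent for different vertices.

An arc is *usable* if it is not heavy, its tail is outside $Y$, its head is open, and its colour is not blocked at its tail. Let $n(w)$ be the number of usable arcs with tail $w$. Let $b(v,\gamma)$ be the number of $w\in N(v)$ having a neighbour outside $N(v)$ that receives $\gamma$ from a kept move. Put $D=d\pi(1-\rho)$.

**Lemma 7.** *There is an outcome with the following properties, for all vertices and colours.*

* **(Q1)** *If $w\notin Y$, then $D-\Delta^{3/4}\le n(w)\le D+s_w\Delta+\Delta^{3/4}$. Each vertex is the head of at most $D$ usable arcs.*
* **(Q2)** *There are $D\pm\Delta^{3/4}$ arcs of colour $\gamma$ with tail in $N(v)\setminus Y$ and open head.*
* **(Q3)** *At most $2\rho\Delta$ neighbours of $v$ lie in $Y$, and at most $2\rho\Delta$ are not open. There are at least $(s_v/2-\lambda)\Delta^2$ ordered pairs of distinct nonadjacent vertices in $N(v)\setminus Y$.*
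* **(Q4)** $\sum_\gamma\sum_{v\in T_z(\gamma)}b(v,\gamma)/(s_v+\lambda)\le\Delta^3$.
* **(Q5)** *For $\Omega(\delta^3\Delta)$ of the colours in (P4), the vertices $w^\gamma,u^\gamma,(u^\gamma)^\alpha$ are all reserved.*
* **(Q6)** *At most $2h$ vertices of $T_z(\alpha)$ receive colour $\alpha$.*

*Proof.* **Expectations for (Q1)–(Q3).** Conflicting moves cannot both be kept. Two distinct moves are both kept with probability at most twice the product of their weights. Inclusion–exclusion therefore gives
$$\Pr(w\in Y)=\rho+O(\Delta^{-1/3}),$$
$$\rho-s_w-O(\Delta^{-1/3})\le\Pr(\gamma\text{ is blocked at }w)\le\rho+O(\Delta^{-1/3}).$$

Each of these two events has covariance $O(1/\Delta)$ with the event that a given vertex $u$ is open. To see this, write the event as "a member of $\mathcal F$ is kept". Ignoring all moves with head $u$ makes it independent of the status of $u$. This changes the event only in two situations.

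* A member of $\mathcal F$ with head $u$ is sampled. All such members contain one fixed arc.
* Another member $g$ of $\mathcal F$ is sampled together with a conflicting move with head $u$. The latter move contains one of at most four arcs determined by $g$.

Both situations have probability $O(1/\Delta)$.

It follows that the count in (Q2) has mean $D+O(\Delta^{2/3})$. Likewise, the number of non-heavy arcs out of $w$ with open head and unblocked colour has mean between $D-O(\Delta^{2/3})$ and $D+s_w\Delta+O(\Delta^{2/3})$. This number is $n(w)$ when $w\notin Y$.

For a non-heavy arc of colour $\gamma$ with tail $w$, the probability that $w\in Y$ and $\gamma$ is also blocked at $w$ is $O(\rho^2)$. So the mean number of non-heavy arcs into $u$ with tail outside $Y$ and unblocked colour is at most
$$d\bigl(1-2\rho+O(\rho^2)\bigr)\le D-\delta\Delta/20.$$

The first two counts in (Q3) have mean at most $(1+o(1))\rho\Delta$. For its last assertion, the number of ordered nonadjacent pairs meeting $Y$ is at most $2\Delta$ times
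$$\sum_{w\in N(v)\cap Y}|N(v)\setminus N(w)|/\Delta,$$
and this sum has mean at most $2\rho s_v\Delta$.

**Concentration for (Q1)–(Q3).** Each quantity just considered is a sum of at most $\Delta$ terms in $[0,1]$. Term $i$ is determined by at most one coin and by which members of a family $\mathcal F_i$ are sampled and kept. Each $\mathcal F_i$ has total weight $O(1)$. Each move belongs to $O(1)$ of the families, and each coin affects at most one term.

Generate the sample as the union of $\Delta$ independent samples. A move or dummy with sampling probability $p$ appears in each of them with probability $1-(1-p)^{1/\Delta}\le2p/\Delta$. Resample one of these samples, and let $\mathcal S$ be the set of members of $\bigcup_i\mathcal F_i$ appearing in the others. W.o.p. $|\mathcal S|=O(\Delta)$, and each move or dummy conflicts with $O(h)$ members of $\mathcal S$.

A term can change only through a move or dummy that lies in $\bigcup_i\mathcal F_i$ or conflicts with a member of $\mathcal S$. These have total sampling probability $O(\Delta)$. So w.o.p. only $O(h)$ of them occur in the old or new version of the resampled set, and each affects $O(h)$ terms. Lemma 5 bounds the deviation by $O(h^3\sqrt\Delta)$ w.o.p., which suffices.

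**The remaining properties.** Put
$$\iota(y,\gamma)=\sum_{v\in T_z(\gamma):\ y\notin N(v)}\frac{|N(v)\cap N(y)|}{s_v+\lambda}.$$
Then $\iota(y,\gamma)\le3\Delta^2/\lambda$ and $\sum_y\iota(y,\gamma)\le3\Delta^3$. The sum in (Q4) is at most the sum of $\iota(\text{tail},\text{colour})$ over the arcs of all sampled moves. This is a sum of independent variables of size $O(\Delta^2/\lambda)$ with mean $O(\rho\Delta^3)$. Chernoff's bound gives (Q4) w.o.p. It also gives (Q6), since the relevant moves have total weight $O(\rho)$.

In (Q5), each colour succeeds with probability at least $(\delta/6)^3$, and the status of a vertex affects at most three colours. Lemma 5 applies, and the Local Lemma completes the proof. ∎

## 6. Colouring almost all vertices

**Lemma 8.** *There is a set of usable arcs, called accepted arcs, with distinct tails and distinct heads, such that giving each tail the colour of its arc properly extends the colouring of $Y$. Moreover, let $X$ be the set of vertices still uncoloured, and let $L(v)$ be the set of colours appearing on no neighbour of $v$. Then for all $z,\alpha$:*

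* **(R1)** $|X\cap T_z(\alpha)|=O(\lambda\Delta)$;
* **(R2)** *at most $\sqrt\Delta$ vertices of $T_z(\alpha)$ have colour $\alpha$;*
* **(R3)** $\displaystyle\sum_\gamma\ \sum_{v\in T_z(\gamma):\ \gamma\in L(v)}\frac1{|L(v)|+\lambda\Delta}=O(h\Delta)$.

The proof occupies the rest of this section.

### A fractional solution

Give each usable arc $e$ with tail $w$ the value
$$x(e)=\frac{1-\lambda}{\max\{n(w),D\}}=\Theta(1/\Delta).$$
Other arcs have value 0. Write $x(w,\gamma)$ for the value of the arc of colour $\gamma$ out of $w$, or 0 if there is none, and put $x(S,\gamma)=\sum_{w\in S}x(w,\gamma)$.

By (Q1), the values out of any $w\notin Y$ sum to a number in $[1-2\lambda,1-\lambda]$. The values into any vertex sum to at most $1-\lambda$. By (Q2),
$$x(N(v),\gamma)\le1-\lambda/2.\tag{4}$$
If $\gamma$ is not blocked at $v$, then also
$$x(N(v),\gamma)\ge1-O\bigl(\lambda+hs_v+b(v,\gamma)/\Delta\bigr).\tag{5}$$
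Indeed, by (3), at most $hs_v\Delta+b(v,\gamma)$ of the arcs in (Q2) are unusable. A usable arc out of $w$ has value at least $(1-O(\lambda+s_w))/D$. Summing and using (1) gives (5).

### Slots and an invariant

Each vertex has a *tail slot* and a *head slot*. An arc uses the tail slot of its tail and the head slot of its head. Slots are initially *free* and may later become *spent*.

Put $\ell=\lambda^{-4}$. Split the colours into sets $\Gamma_1,\dots,\Gamma_\ell$ of size at most $2\Delta/\ell$. Round $j$ uses the colours of $\Gamma_j$. For a slot $r$, let $x_j(r)=O(1/\ell)$ be the total value of the arcs using $r$ with colours in $\Gamma_j$. Define
$$p_j(r)=1-\sum_{i<j}\Bigl(x_i(r)+\frac\lambda{2\ell}\Bigr),\qquad q_j(r)=1-\frac{p_{j+1}(r)}{p_j(r)}.$$
Then $p_j(r)\ge\lambda/2$ for $j\le\ell+1$, and $q_j(r)=O(\lambda^3)$.

Let $I_j(r)=1/p_j(r)$ if $r$ is free before round $j$, and let $I_j(r)=0$ otherwise. For an arc $e$ with slots $r,r'$, put
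$$y_j(e)=x(e)I_j(r)I_j(r')=O(\lambda^{-2}/\Delta).$$
We extend the notation $x(w,\gamma)$ and $x(S,\gamma)$ to $y_j$. We track three kinds of sums.

* **(a)** For each slot $r$ and each $i\ge j$: the sum of $x(e)I_j(r_e)$ over arcs $e$ using $r$ with colours in $\Gamma_i$, where $r_e$ is the other slot of $e$.
* **(b)** For each $v$ and each $\gamma\in\bigcup_{i\ge j}\Gamma_i$: the sum $\sum_{w\in N(v)}f(w)y_j(w,\gamma)$. Here $f$ is the constant 1, or the indicator of $N(v)\setminus N[w']$ for some $w'\in N(v)$, or the function $w\mapsto x(N(v)\setminus N[w],\gamma)$.
* **(c)** For each $z,\alpha$: the sum of $I_j(r)/\Delta$ over the tail slots of $T_z(\alpha)\setminus Y$.

Write $\Sigma_j$ for the value of any such sum before round $j$. We maintain
$$|\Sigma_j-\Sigma_1|\le(j-1)\bigl(\lambda^{11/2}\Sigma_1+\Delta^{-1/3}\bigr).\tag{6}$$
The right side is always at most $\lambda^{3/2}\Sigma_1+\lambda^6$.

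Assume (6) before round $j$, and write $y=y_j$. By (a), every free slot $r$ satisfies
$$\sum_{e\text{ uses }r,\ \text{colour in }\Gamma_j}y(e)=\frac{x_j(r)+o(\lambda/\ell)}{p_j(r)}\le q_j(r).\tag{7}$$
Let $\sigma(v,\gamma)=O(s_v)$ be the sum of $x(w,\gamma)x(w',\gamma)$ over ordered pairs of distinct nonadjacent $w,w'\in N(v)$. For $\gamma\in\Gamma_j$, (b) gives
$$y(N(v),\gamma)=x(N(v),\gamma)+o(\lambda),\qquad \sum_{w,w'}y(w,\gamma)y(w',\gamma)=\sigma(v,\gamma)+o(\lambda),\tag{8}$$
where the last sum is over the same pairs. For that sum, use the second choice of $f$ on the inner sum and the third choice on the outer sum. By (4) and (8), $y(N[v],\gamma)\le1$.

### One round

Independently for each $\gamma\in\Gamma_j$, give each vertex $w$ an exponential clock of rate $y(w,\gamma)$ and a private dummy clock of rate $1-y(N[w],\gamma)$. *Choose* the arc of colour $\gamma$ out of $w$ if the clock of $w$ rings before its dummy and before the clocks of all its neighbours.

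An arc $e$ is chosen with probability $y(e)$. Chosen arcs of one colour have nonadjacent tails. For distinct arcs,
$$\Pr(e\text{ and }e'\text{ are chosen})\le2y(e)y(e').\tag{9}$$
For different colours this follows from independence. For one colour and nonadjacent tails, each order of the two rings contributes at most $\int_0^\infty y(e)y(e')\,t\exp(-t)\,dt$.

A slot is *hit* if a chosen arc uses it. *Accept* a chosen arc if neither of its slots is hit by a smaller colour of $\Gamma_j$, and give its tail its colour. All hit slots become spent. Using private coins, spend additional free slots so that each free slot $r$ is spent with probability exactly $q_j(r)$. This is possible by (7). The colouring stays proper, and accepted arcs never share a slot.

We use the following observation for concentration.

**(H)** W.o.p., a given slot is hit by $O(h)$ colours, and a given colour hits at most $\Delta^{1/20}$ slots in a given set of $O(h\Delta)$ slots.

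The first part is Chernoff's bound. For the second, an arc is chosen after time $h$ with probability at most $\exp(-h)$. The number of relevant clocks ringing by time $h$ has mean $O(h^2\lambda^{-2})$, so Chernoff's bound applies again.

### Maintaining the invariant

By construction, $\mathbb EI_{j+1}(r)=I_j(r)$. Let $e$ be an arc whose colour belongs to a later round. No arc of the current round uses both its slots. By (9), both are spent in this round with probability $O(\lambda^6)$, so $\mathbb Ey_{j+1}(e)=(1+O(\lambda^6))y_j(e)$. Hence every sum still being tracked satisfies $\mathbb E\Sigma_{j+1}=(1+O(\lambda^6))\Sigma_j$.

Each sum has $O(\Delta)$ terms of size $O(\lambda^{-2}/\Delta)$, and different terms depend on different slots. Apply Lemma 5, treating all clocks of one colour as a single variable and each relevant coin as another. By (H), the deviation is w.o.p. $o(\Delta^{-1/3})$. Thus (6) persists w.o.p.

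We impose some further requirements in each round, described next. Each holds w.o.p., so the Local Lemma lets us impose them together with (6).

### Proof of (R1) and (R2)

We require that each $\alpha\in\Gamma_j$ hits at most $\Delta^{1/20}$ tail slots of $T_z(\alpha)$, as in (H). With (Q6), this gives (R2).

Call $w\notin Y$ *lost* in round $j$ if its tail slot $r$ becomes spent but $w$ is not coloured. A chosen arc is accepted with conditional probability $1-O(\lambda^3)$. By (7), the probability that $w$ is lost is $O(\lambda/\ell)I_j(r)$. By (c), the mean number of vertices lost in $T_z(\alpha)$ is $O(\lambda\Delta/\ell)$.

Resampling one colour can affect whether $w$ is lost only by hitting its tail slot, or the head slot of an arc of another colour chosen out of $w$. By (H), w.o.p. there are $O(h\Delta)$ such slots, each relevant to $O(h)$ vertices. So the count changes by $O(h\Delta^{1/20})$ w.o.p. By Lemma 5, we may require it to be $O(\lambda\Delta/\ell)$.

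Finally, $p_{\ell+1}(r)\le2\lambda$ for every tail slot outside $Y$. By (c), only $O(\lambda\Delta)$ such slots of $T_z(\alpha)$ remain free at the end. This proves (R1).

### Proof of (R3)

Let $\gamma\in\Gamma_j$ be unblocked at $v$, and let $Z$ count the chosen arcs of colour $\gamma$ with tails in $N(v)$. Then $\mathbb EZ=y(N(v),\gamma)\le1$ and
$$\Pr(Z=0)=1-\mathbb EZ+\mathbb E(Z-1)^+.\tag{10}$$

We first bound $|L(v)|$ from below. For distinct nonadjacent $w,w'\in N(v)$, consider the event that their clocks ring by time 1, while their dummies and all other vertex clocks in $N(v)\cup N(w)\cup N(w')$ do not. It has probability at least $\exp(-3)\,y(w,\gamma)y(w',\gamma)$ and implies $Z\ge2$. These events are disjoint for different unordered pairs. By (8) and (10),
$$\Pr(Z=0)\ge\Omega(\sigma(v,\gamma))-o(\lambda).$$

By (P2) and (Q3), for any two vertices of $N(v)\setminus Y$, at least $\Delta/6$ colours are unblocked at $v$ and occur on usable arcs out of both. By (Q3), the sum of $\sigma(v,\gamma)$ over all unblocked colours is therefore at least $\Omega(s_v\Delta)-O(\lambda\Delta)$.

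Within a round the events $Z=0$ are independent for different colours. We require their number to be at least its mean minus $\Delta^{2/3}$. Since $Z=0$ implies $\gamma\in L(v)$, summing over rounds gives $|L(v)|\ge\Omega(s_v\Delta)-O(\lambda\Delta)$. Hence
$$|L(v)|+\lambda\Delta=\Omega\bigl((s_v+\lambda)\Delta\bigr).\tag{11}$$

For the upper bound, use $(Z-1)^+\le\binom Z2$ in (10). By (5), (8) and (9),
$$\Pr(Z=0)=O\bigl(\lambda+hs_v+b(v,\gamma)/\Delta\bigr).\tag{12}$$
Let $\beta(v,\gamma)$ be the total $y$-value of the arcs of colour $\gamma$ with tails in $N(v)$ that have a slot hit by a smaller colour of $\Gamma_j$. Its mean is $O(\lambda^3)$. By (H) and Lemma 5, it is w.o.p. at most $\lambda$. Given the clocks of the smaller colours, the probability that $\gamma\in L(v)$ is at most $\Pr(Z=0)+\beta(v,\gamma)$. A colour blocked at $v$ never lies in $L(v)$.

Expose the colours of $\Gamma_j$ in increasing order, and put
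$$\Phi_\gamma=\sum_{v\in T_z(\gamma):\ \gamma\in L(v)}\frac1{s_v+\lambda}\le\frac{3\Delta}\lambda.$$
By Azuma's inequality, w.o.p. $\sum_{\gamma\in\Gamma_j}\Phi_\gamma$ exceeds the sum of its successive conditional means by at most $\Delta^{7/4}$. By (12), we may therefore require
$$\sum_{\gamma\in\Gamma_j}\Phi_\gamma\le\Delta^{7/4}+\sum_{\gamma\in\Gamma_j}\sum_{v\in T_z(\gamma)}O\Bigl(h+\frac{b(v,\gamma)}{\Delta(s_v+\lambda)}\Bigr).$$
Summing over rounds and using (Q4) gives $\sum_\gamma\Phi_\gamma=O(h\Delta^2)$. Together with (11), this proves (R3) and Lemma 8. ∎

## 7. Completing the vertex colouring

**Lemma 9.** *There are a set $W$ with $X\subseteq W\subseteq V(G)\setminus Y$ and a proper $(\Delta+1)$-colouring $c$ of $V(G)$, agreeing with the current colouring outside $W$, such that for every $z$,*
$$|\{w\in W:w\in T_z(c(w))\}|\le h^{-10}\Delta.\tag{13}$$

*Proof.* Form $U$ by selecting each vertex outside $X\cup Y$ independently with probability $\tau$. Uncolour $U$, and put $W=X\cup U$. By (Q3) and (R1), w.o.p. a given vertex has $(1+o(1))\tau\Delta$ neighbours in $W$. We require this everywhere.

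For $v\in W$, let $L'(v)$ be the set of colours absent from $N(v)\setminus W$. It contains $L(v)$ and has more elements than $v$ has neighbours in $W$. Thus $|L'(v)|=\Omega(|L(v)|+\tau\Delta)$. Let $g_z(v)$ be the proportion of colours $\alpha\in L'(v)$ for which $v\in T_z(\alpha)$. We claim that we can also ensure
$$\sum_{v\in W}g_z(v)=O(h\tau\Delta).\tag{14}$$

By (R1), the vertices of $X$ contribute $O(\lambda\Delta/\tau)=O(\tau\Delta)$. For each $\alpha\notin L(v)$, fix in advance a neighbour $w(v,\alpha)$ of $v$ with colour $\alpha$. The contribution of $U$ is at most a constant times
$$\sum_\alpha\sum_{v\in T_z(\alpha)}\frac{\mathbf 1[v\in U]\ \mathbf 1[\alpha\in L(v)\text{ or }w(v,\alpha)\in U]}{|L(v)|+\tau\Delta}.$$
By (R3), this has mean $O(h\tau\Delta)$. It has $O(\Delta^2)$ terms, each at most $1/(\tau\Delta)$ and depending on at most two vertices. Each vertex affects $O(\Delta)$ terms. The squared influences therefore sum to $O(\Delta/\tau^2)$. By the bounded differences inequality, a deviation of $\tau\Delta$ has probability $\exp(-\Omega(\tau^4\Delta))$. We may thus fix $U$ satisfying (14).

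We now colour greedily in a random order from random sublists, an idea also used by Assadi and Yazdanyar [1]. Put $J=\lceil\tau\Delta/h\rceil$, and assign each $v\in W$ an independent uniform layer $j(v)\in\{1,\dots,J\}$. By Chernoff's bound and the Local Lemma, we can ensure that every vertex has between $h/2$ and $2h$ neighbours in each layer, and that for every $z$,
$$\sum_{v\in W}\frac{g_z(v)}{j(v)}=O(h^2\log\Delta).\tag{15}$$

Colour the layers in the order $J,J-1,\dots,1$. When layer $j$ is reached, each of its vertices $v$ still has at least a fraction $j/(4J)$ of its neighbours in $W$ uncoloured. So at least $j|L'(v)|/(4J)$ colours are available at $v$. There are also more available colours than neighbours of $v$ in layer $j$.

Independently for each such $v$, choose a uniformly random set of available colours, of size one more than its number of neighbours in the layer. This size is at most $3h$. The probability that the set contains some $\alpha$ with $v\in T_z(\alpha)$ is at most $12hJg_z(v)/j$. By Chernoff's bound and the Local Lemma, we can ensure for every $z$ that the number of vertices for which this happens is at most twice its mean plus $h$. Colour the layer greedily from the chosen sets.

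By (15), the left side of (13) is $O(h^3J\log\Delta)=O(h^{-11}\Delta\log\Delta)$, which is at most $h^{-10}\Delta$. ∎

## 8. Recolouring the edges

The vertex colouring $c$ is now final. Each vertex $w$ with $c(w)\ne m(w)$ *marks* its incident edge of colour $c(w)$. Since $c$ is proper, no edge is marked twice. Vertices outside $W$ mark the edges of their arcs from Sections 5 and 6.

Each vertex is the head of at most one kept move or accepted arc. By (13), each vertex is therefore incident with at most $3+h^{-10}\Delta$ marked edges. By (R2) and (13), at most $2h^{-10}\Delta$ vertices of $T_z(\alpha)$ have colour $\alpha$.

### Absorbers

Suppose $w\in W$ marks the edge $wu$, of colour $\alpha$. For a colour $\gamma$ counted in (Q5), put
$$w'=w^\gamma,\qquad u'=u^\gamma,\qquad u''=(u')^\alpha.$$
Then $w'wuu'u''$ has edge colours $\gamma,\alpha,\gamma,\alpha$. It is a path, or a 4-cycle if $u''=w'$. Call it an *absorber for $w$* if its three edges other than $wu$ are unmarked. Its *auxiliary vertices* $w',u',u''$ are reserved and lie on the side opposite to $w$.

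Only $O(h^{-10}\Delta)$ choices of $\gamma$ make $ww'$ or $uu'$ marked. If $u'u''$ is marked, then $u'$ or $u''$ has colour $\alpha$. Both lie in $T_u(\alpha)$, so this also excludes only $O(h^{-10}\Delta)$ choices. By (Q5), $w$ has $\Omega(h^{-9}\Delta)$ absorbers.

Call two absorbers for different vertices *incompatible* if they share an edge or an auxiliary vertex. If $z$ is auxiliary in an absorber for $w$, then $w\in T_z(c(w))$, and $z$ is auxiliary in at most three absorbers for $w$. By (13), $z$ is auxiliary in at most $3h^{-10}\Delta$ absorbers altogether.

An edge shared by absorbers for different vertices is unmarked, so it contains an auxiliary vertex of each. An absorber has at most five vertices, and is therefore incompatible with at most $15h^{-10}\Delta$ others. By Haxell's theorem, we can select pairwise compatible absorbers, one for each vertex of $W$ that marks an edge.

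### The final colouring

Introduce two new colours, red and blue. The *side colour* of a vertex is red if it lies in $A$ and blue if it lies in $B$. Perform the following operations, which involve pairwise disjoint sets of edges.

1. For each kept single arc $(v,u)$, and each accepted arc $(v,u)$ with $v\notin W$, give $vu$ the side colour of $v$.
2. For each kept double $(a,u),(v,u)$, give $vu$ the side colour of $v$ and give $au$ the colour $m(a)$.
3. For each selected absorber, give $ww'$ the side colour of $w$, give $wu$ colour $\gamma$, and give $uu'$ colour $\alpha$. Give $u'u''$ the side colour of $w$ if $u''\ne w'$, and colour $\gamma$ if $u''=w'$.

Consider first the old colours. At any vertex, an operation uses only old colours that it has itself removed there, with one exception: operation 2 uses $m(a)$ at $a$. That colour was missing at $a$, and $a$ is a tail of only one kept move. So every old colour still forms a matching.

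If $v$ marks an edge, the operation containing that edge removes $c(v)$ at $v$, and no operation restores it. If $v$ marks no edge, then $v\in W$ and $c(v)=m(v)$, and this colour stays absent at $v$. Hence no edge has the colour of one of its ends.

Now consider red and blue. The side colour of $v$ appears at $v$ at most once, namely in the operation containing the edge marked by $v$. The other new colour can appear at $v$ only in three cases:

* $v$ is the head of a kept move, in which case it is neither open nor reserved;
* $v$ is the head of an accepted arc, in which case it is open;
* $v$ is an auxiliary vertex of a selected absorber, in which case it is reserved.

These cases are mutually exclusive, and each contributes at most one edge. So red and blue also form matchings.

We have constructed a total colouring of $G$ with $(\Delta+1)+2$ colours. This proves Theorem 3. ∎

## 9. Concluding remark

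The constant 3 in Theorem 1 is within one of optimal. A $k$-regular bipartite graph with $c=1$ on one side and $c=2$ on the other needs $k+2$ colours. The List Edge Colouring Conjecture would imply that $k+2$ always suffices, and this would extend Theorem 3 to every $\Delta$. Related questions on extending precoloured edges are studied in [6].

## References

1. S. Assadi and H. Yazdanyar, Simple sublinear algorithms for (Δ+1) vertex coloring via asymmetric palette sparsification, *Proc. SOSA* (2025).
2. M. Basavaraju, L. S. Chandran, M. C. Francis and A. Naskar, Weakening Total Coloring Conjecture: Weak TCC and Hadwiger's Conjecture on total graphs, arXiv:2107.09994.
3. M. Behzad, *Graphs and Their Chromatic Numbers*, PhD thesis, Michigan State University, 1965.
4. G. Chen, F. Folz and S. Shan, A proof of the Conformability Conjecture, arXiv:2612.08238.
5. A. Dalal, J. McDonald and S. Shan, Total coloring graphs with large maximum degree, arXiv:2405.07382.
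6. K. Edwards, A. Girão, J. van den Heuvel, R. J. Kang, G. J. Puleo and J.-S. Sereni, Extension from precoloured sets of edges, arXiv:1407.4339.
7. F. Galvin, The list chromatic index of a bipartite multigraph, *J. Combin. Theory Ser. B* 63 (1995), 153–158.
8. P. E. Haxell, A note on vertex list colouring, *Combin. Probab. Comput.* 10 (2001), 345–347.
9. H. R. Hind, An upper bound for the total chromatic number, *Graphs Combin.* 6 (1990), 153–159.
10. M. Molloy and B. Reed, A bound on the total chromatic number, *Combinatorica* 18 (1998), 241–280.
11. M. Molloy and B. Reed, *Graph Colouring and the Probabilistic Method*, Springer, 2002.
12. V. G. Vizing, Some unsolved problems in graph theory, *Uspekhi Mat. Nauk* 23 (1968), 117–134.
13. L. Warnke, On the method of typical bounded differences, *Combin. Probab. Comput.* 25 (2016), 269–299.
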